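\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[includehead,includefoot,margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\AF}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbf{k}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ida}{\mathfrak{a}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\rdim}{rdim}

\begin{document}

\title{Non-linear finite subgroups of the affine Cremona group}
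\author{Claude}
\date{Autonomous unpublished manuscript}


\thanks{{\it 2020 Mathematics Subject Classification}: 14R10, 14R20,
  14L30, 20C15.\\
  \mbox{\hspace{11pt}}{\it Key words}: affine Cremona group, finite
  subgroup, representation dimension, root vector, equivariant vector
  bundle.}

\begin{abstract}
  Let $\AF^n$ be the affine space over an algebraically closed field
  of characteristic zero. We show that a finite subgroup of the affine
  Cremona group $\Aut(\AF^n)$ need not be isomorphic, even as an
  abstract group, to a subgroup of $\GL_n$. In fact no polynomial
  bound holds: for all large $n$, some finite subgroup of
  $\Aut(\AF^n)$ has no faithful linear representation of dimension
  less than $n^{(\log n)/80}$.
\end{abstract}

\maketitle

\section*{Introduction}

We work over an algebraically closed field $\KK$ of characteristic
zero. We write $\Aut(\AF^n)$ for the affine Cremona group of all
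polynomial automorphisms of $\AF^n$, and $\Aut^*(\AF^n)$ for the
subgroup of those with Jacobian $1$. The representation dimension
$\rdim G$ of a finite group $G$ is the least $d$ such that $G$ embeds
in $\GL_d(\KK)$.

In several respects $\Aut(\AF^n)$ resembles $\GL_n$. Its tori of
dimension at least $n-1$ are conjugate to diagonal ones \cite{Bia}, and
Liendo \cite{Lie} proved that the root vectors of $\Aut^*(\AF^n)$ are,
up to scalars, the derivations
$\mathbf{x}^\alpha\frac{\partial}{\partial x_i}$ with $\alpha_i=0$.
For $n\leq 2$, all finite subgroups are conjugate to linear ones. In
higher dimension there are non-linearizable actions, both of reductive
groups \cite{Sch} and of finite groups \cite{MMP,FrMo}. These examples
are vector bundles over representations, so they have fixed points. A
finite group with a fixed point acts faithfully on the tangent space
there, and hence is still \emph{isomorphic} to a subgroup of $\GL_n$.
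This applies to every subgroup of prime power order
\cite[Theorem~1.2]{Ser09}.

The weakest form of the linearization problem for finite groups is
therefore whether $\Aut(\AF^n)$ and $\GL_n$ have the same finite
subgroups up to isomorphism. Duncan, Heath and Urech \cite{DHU} studied
the birational analogue. They showed that the largest representation
dimension of a finite group of birational transformations of $\AF^n$ is
finite, and at least $2^n$. Their lower bound comes from actions on
algebraic tori. In topology, Zimmermann \cite{Zim} found finite groups
that act on $S^d$, though not smoothly, and do not embed in
$\operatorname{O}(d+1)$.

For an odd prime $p$, let $G_{p,r}$ be the central product of $r$
copies of $\SL_2(\FF_p)$, that is,
$$G_{p,r}=\SL_2(\FF_p)^r\big/
\{(\epsilon_1,\ldots,\epsilon_r)\mid \epsilon_i=\pm1,\
\epsilon_1\cdots\epsilon_r=1\}\,.$$
In this paper we use these groups to prove the following theorem, where
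$\log$ is the natural logarithm.

\begin{theorem}\label{theo}
  For every sufficiently large $n$, the group $\Aut^*(\AF^n)$ contains
  a finite perfect subgroup $G$ with
  $$\rdim G\geq n^{(\log n)/80}\,.$$
  More precisely, there is a constant $m_0$ such that, for every prime
  $p\equiv 11 \pmod{1800}$ and every $r\geq 1$ with
  $2^r\geq r\,m_0\,p^3$, the group $G_{p,r}$ acts faithfully on the
  affine space of dimension $2\cdot 60^r$, whereas
  $\rdim G_{p,r}\geq\big(\frac{p-1}{2}\big)^r$.
\end{theorem}

Such a group $G$ can have no fixed point in $\AF^n$; see \cite{Kra,Pop}
for the fixed point problem. So we first need an action without fixed
points, which we construct in Section~\ref{sec-roots} from the
simplicial action of Floyd and Richardson \cite{FlRi}. The point is that
an elementary collapse of a simplicial complex can be performed by a
root vector. We then obtain the action of $G_{p,r}$ on the total space
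of an equivariant vector bundle whose rank is far smaller than
$\rdim G_{p,r}$. The bundle comes from a virtual representation of
$\SL_2(\FF_p)$ of degree $60$ that is a genuine representation of every
stabilizer. We have not optimized the constants, and we know neither
the least $n$ for which $\rdim G>n$ occurs nor the true order of growth.

Several tools are borrowed. The varieties of Section~\ref{sec-roots}
are relatives of the affine modifications of \cite{KaZa}, and we compare
them by a variant of Danielewski's fiber product trick \cite{Dan}.
Roots of Stanley--Reisner varieties are studied, for another purpose,
in \cite{DiSa}. Building equivariant bundles from compatible
representations of the stabilizers is a familiar method in topology,
see \cite{LuOl}. The general position argument of
Section~\ref{sec-proof} is an equivariant form of Serre's
\cite{Ser58}.

\section{Root vectors and simplicial collapses}\label{sec-roots}

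An affine scheme $X$ of finite type over $\KK$ is called \emph{stably
trivial} if $X\times\AF^j$ is an affine space for some $j$. We write
$X\sim X'$ if either both or neither of $X$ and $X'$ are stably
trivial.

\begin{lemma}\label{torsor}
  If $X$ is affine and $X'\to X$ is a torsor under a vector bundle,
  then $X\sim X'$.
\end{lemma}
\begin{proof}
  Since $X$ is affine, the torsor has a section, so $X'$ is a vector
  bundle over $X$. If one of the two schemes is stably trivial, then
  $X$ is a retract of an affine space. Vector bundles on affine spaces
  are trivial by the Quillen--Suslin theorem \cite{Qui}, so the same
  holds on $X$. Thus $X'\simeq X\times\AF^j$.
\end{proof}

Let $Y\subseteq\AF^d$ be a closed subscheme and let $g$ be a column of
$e$ regular functions on $Y\times\AF^j$. We denote by
$Z(Y,g)\subseteq Y\times\AF^j$ the zero scheme of $g$. We lift $g$ to
$\AF^d\times\AF^j$, choose a column $f$ of $l$ generators of the ideal
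of $Y\times\AF^j$, and let
$$X(Y,g)=\big\{(w,a,u)\in\AF^d\times\AF^j\times\Mat_{e\times l}\mid
uf=g\big\}\,.$$
Changing the lift amounts to translating $u$, and adding a redundant
generator to $f$ multiplies $X(Y,g)$ by an affine space. Hence these
choices do not matter up to $\sim$. Note that a point of $X(Y,g)$ with
$w\in Y$ lies over $Z(Y,g)$. We say that $g$ is \emph{regular} if
$Z=Z(Y,g)$ is non-empty and the entries of $g$ form a basis of the
$\OO(Z)$-module $(g)/(g)^2$, where $(g)\subseteq\OO(Y\times\AF^j)$.

\begin{lemma}\label{moves}
  \begin{enumerate}
  \item[(i)] Let $g$ and $g'$ be regular columns on $Y\times\AF^j$ and
    $Y\times\AF^{j'}$. If $Z(Y,g)$ and $Z(Y,g')$ are isomorphic over
    $Y$, then $X(Y,g)\sim X(Y,g')$.
  \item[(ii)] Let $Y'\subseteq Y$ be a closed subscheme with the same
    support, equal to $Y$ in a neighborhood of the image of $Z(Y,g)$.
    Then $X(Y,g)\sim X(Y',g)$.
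  \end{enumerate}
\end{lemma}
\begin{proof}
  (i) Adding a variable $c$ together with an entry $c-\phi(w,a)$
  preserves the zero scheme and the regularity, and multiplies
  $X(Y,g)$ by an affine space. The given isomorphism expresses each of
  the two sets of extra variables in terms of the other. So we may
  assume that $j=j'$ and that $g$ and $g'$ define the same subscheme
  $Z$. They then have the same length, and $g'=Mg$ for a square matrix
  $M$ that is invertible at every point of $Z$. We lift $M$ and $g$,
  and take $Mg$ as the lift of $g'$.

  Let $P$ be a matrix whose $t$ rows generate the module of relations
  among the entries of $f$, and consider
  $$X(Y,g)\times\Mat_{e\times t}\to X(Y,g'),\quad
  (w,a,u,\xi)\mapsto(w,a,Mu+\xi P)\,.$$
  Over the target, with coordinates $(w,a,u')$, the source is defined
  by the linear system
  $$uf=g,\qquad Mu+\xi P=u'\,.$$
  Where $\det M\neq0$, the solutions are $u=M^{-1}(u'-\xi P)$ with
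  $\xi$ arbitrary. Where $w\notin Y$, the column $f$ is unimodular, so
  the relations form a vector bundle and the first equation defines a
  torsor under a vector bundle. For each of its solutions the rows of
  $u'-Mu$ are relations, so the second equation does too. These two
  open sets cover $X(Y,g')$. Hence the morphism is a torsor under a
  vector bundle, and Lemma~\ref{torsor} applies.

  (ii) Let $f$ and $f'$ generate the ideals $I\subseteq I'$ of $Y$ and
  $Y'$. Write $f=\Lambda f'$, and let $P'$ be a matrix of relations for
  $f'$, with $t$ rows. The linear map $(u,\xi)\mapsto u\Lambda+\xi P'$
  has cokernel $(I'/I)^e$. By assumption no point of $X(Y',g)$ lies
  over the support of $I'/I$, so this map is surjective over $X(Y',g)$.
  It therefore makes $X(Y,g)\times\Mat_{e\times t}$ a torsor under a
  vector bundle over $X(Y',g)$.
\end{proof}

\begin{remark}\label{extend}
  We will use a standard extension trick, cf.\ \cite{Kal}. Let $F$ be
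  an isomorphism between two closed subschemes of $\AF^q$, and extend
  $F$ and $F^{-1}$ to polynomial maps $F_1,F_2:\AF^q\to\AF^q$. Apply in
  turn the automorphisms
  $$(y,y')\mapsto(y,y'+F_1(y)),\quad (y,y')\mapsto(y-F_2(y'),y'),\quad
  (y,y')\mapsto(y',y)$$
  of $\AF^{2q}$. On the first subscheme, placed in $\AF^q\times\{0\}$,
  the composite is $(y,0)\mapsto(F(y),0)$. The same formulas work in
  the presence of a parameter.
\end{remark}

Let now $S=\KK[x_1,\ldots,x_v]$, $\mm=(x_1,\ldots,x_v)$ and
$s=x_1+\cdots+x_v$. We fix a subalgebra $R\subseteq S$ containing
$\mm^N$ for some $N\geq1$. It has finite codimension in $S$, so it is
finitely generated. We choose $q$ generators lying in $\mm$ and use
them to embed $\spec R$ in $\AF^q\times\{0\}\subseteq\AF^{2q}$. For an
ideal $I\subseteq\mm$ of $S$ we let
$$\widetilde Y_I=\spec S/I,\qquad
Y_I=\spec R/(R\cap I)\subseteq\AF^{2q}\,.$$
Since $R\supseteq\mm^N$, the morphism $\widetilde Y_I\to Y_I$ is
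bijective and is an isomorphism outside the origin. The function $1-s$
need not belong to $R$. In its place we use the column
$$g=\begin{pmatrix} a\,s^N(1-s)\\ 1-a\,s^N\end{pmatrix}\in R[a]^2,
\qquad\text{and we let}\quad X_I=X(Y_I,g)\,.$$
We have $g_2=(1-a)+a(1+s+\cdots+s^{N-1})(1-s)$ and
$g_1=(1-s)-(1-s)g_2$. Hence
\begin{equation}\label{matrix}
  g=M\begin{pmatrix}1-s\\1-a\end{pmatrix}\quad\text{for some }
  M\in\SL_2(\KK[s,a])\,.
\end{equation}
In particular, $Z(Y_I,g)$ is identified with the hyperplane section
$\{s=1\}$ of $\widetilde Y_I$.

\begin{lemma}\label{flow}
  Let $I$ be a homogeneous ideal with $s\notin\sqrt I$, and let
  $h\in\mm^N$. Assume that the $\KK[b]$-algebra $(S/I)[b]$ has an
  automorphism $\theta$ that is congruent to the identity modulo
  $\mm^N$ and satisfies $\theta(s)=s+bh$. Then $X_I\sim X_{I+(h)}$.
\end{lemma}
\begin{proof}
  Let $Y=Y_I$ and $\widetilde Y=\widetilde Y_I$. The schemes
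  $Y_{I+(h)}\subseteq Y\cap\{h=0\}$ differ only in their structure at
  the origin. By Lemma~\ref{moves}(ii),
  $$X_{I+(h)}\sim X(Y\cap\{h=0\},g)=X(Y,g'),\quad\text{where}\quad
  g'=g-h\begin{pmatrix}b_1\\b_2\end{pmatrix}$$
  is a column on $Y\times\AF^3$. Here $b_1,b_2$ are the entries of $u$
  that multiply the generator $h$.

  Since $g'_2=1$ over the origin, we may compute $Z(Y,g')$ in
  $\widetilde Y\times\AF^3$. There the change of variables
  $\binom{b_1}{b_2}=M\binom{b}{c}$ and \eqref{matrix} give
  $$g'=M\begin{pmatrix}\theta(1-s)\\1-a-ch\end{pmatrix}.$$
  The element $1-s$ is not a zero divisor in the graded ring $S/I$, and
  it is not a unit because $s\notin\sqrt I$. Hence $g'$ is regular, and
  $Z(Y,g')$ is isomorphic over $Y$ to $Z'\times\AF^1$, where
  $Z'=\{\theta(1-s)=0\}\subseteq\widetilde Y\times\AF^1$.

  On the other hand, $\theta$ restricts to an automorphism of
  $\OO(Y)[b]$, since $R\supseteq\mm^N$. We regard $\theta(g)$ as a
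  column on $Y\times\AF^3$, with variables $a,b,c$. By \eqref{matrix}
  it is also regular, with zero scheme $Z'\times\AF^1$. Thus
  $X(Y,g')\sim X(Y,\theta(g))$ by Lemma~\ref{moves}(i). Finally,
  Remark~\ref{extend} extends $\theta$ to an automorphism of
  $\AF^{2q}\times\AF^1$ preserving $Y\times\AF^1$, so
  $X(Y,\theta(g))\sim X_I\times\AF^2$.
\end{proof}

Let $K$ be a non-empty simplicial complex with vertices among
$1,\ldots,v$. For $\sigma\subseteq\{1,\ldots,v\}$ we write
$x^\sigma=\prod_{i\in\sigma}x_i$, and we let
$I_K=(x^\tau\mid\tau\notin K)$ be the Stanley--Reisner ideal. Suppose
that a non-empty face $\sigma$ is properly contained in exactly one
face, $\sigma\cup\{i\}$. Removing these two faces is called an
\emph{elementary collapse}.

\begin{lemma}\label{collapse}
  If $K'$ is obtained from $K$ by an elementary collapse, then
  $X_{I_K}\sim X_{I_{K'}}$.
\end{lemma}
\begin{proof}
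  We first show that $X_I\sim X_{\sqrt I}$ for every homogeneous ideal
  $I$ with $s\notin\sqrt I$. If $I\supseteq\sqrt I\cap\mm^N$, this
  follows from Lemma~\ref{moves}(ii). Otherwise there is a homogeneous
  $h\in\mm^N\setminus I$ with $h^2\in I$. Then
  $\theta=1+bh\sum_j x_j\frac{\partial}{\partial x_j}$ is an
  automorphism of $(S/I)[b]$, and $\theta(s)=s+bhs$.
  Lemmas~\ref{flow} and \ref{moves}(ii) give
  $X_I\sim X_{I+(hs)}\sim X_{I+(h)}$. The claim follows by Noetherian
  induction.

  Let now $h=(x^\sigma)^N$, and consider the root vector
  $\partial=h\frac{\partial}{\partial x_i}$. It preserves $I_K$. Indeed,
  let $\tau\notin K$ contain $i$. The monomial $\partial(x^\tau)$ has
  support $\sigma\cup(\tau\setminus\{i\})$. If this were a face, it
  would lie in $\sigma\cup\{i\}$, and so would $\tau$, which is absurd.
  Since $\exp(b\partial)(s)=s+bh$, Lemma~\ref{flow} gives
  $X_{I_K}\sim X_{I_K+(h)}$. The radical of $I_K+(h)$ is $I_{K'}$.
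\end{proof}

\begin{proposition}\label{free}
  Let a finite group $\Gamma$ act simplicially on a finite contractible
  complex $K$, with no fixed point in its geometric realization. Then
  $\Gamma$ acts on some affine space without fixed points.
\end{proposition}
\begin{proof}
  By a theorem of Whitehead \cite{Whi}, a finite contractible
  simplicial complex can be transformed into a single vertex by
  elementary collapses and their inverses. We take $v$ large enough for
  all the complexes in such a sequence. Adding and collapsing an edge
  if necessary, we may assume that the last one is a vertex of $K$,
  which we number $1$. Let $2$ be another vertex in its
  $\Gamma$-orbit.

  The group $\Gamma$ acts on $A=S/I_K$. Write $A=A^\Gamma\oplus A_+$,
  where $A_+$ is the sum of the non-trivial isotypic components. As
  $A_+$ is an $A^\Gamma$-module, the ideal that it generates is
  $J=A_++A_+^2$, and the subalgebra that it generates is $\KK+J$. The
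  zeros of $J$ are the fixed points of $\spec A$. The support of a
  non-zero fixed point would be a $\Gamma$-stable face of $K$, so the
  origin is the only zero. Hence $J\supseteq\mm^NA$ for some $N$.

  We take for $R$ the preimage of $\KK+J$ in $S$. The algebra $\KK+J$
  is generated by a finite-dimensional submodule $A_1\subseteq A_+$. As
  generators of $R$ we take lifts of a basis of $A_1$, followed by
  elements of $I_K$, adding zeros so that $\dim A_1$ divides $q$. We
  regard $W=\AF^{2q}$ as a sum of copies of the dual of $A_1$. Then
  $W^\Gamma=0$, and $Y_{I_K}=\spec(\KK+J)$ is equivariantly embedded in
  the first copy.

  By Lemma~\ref{collapse} we have $X_{I_K}\sim X_I$ with
  $I=(x_2,\ldots,x_v)$. Since $x_1-x_2\in R$, the scheme $Y_I$ is the
  line $\spec\KK[x_1]$. By Remark~\ref{extend} we may move it to the
  $w_1$-axis, with $w_1=x_1$. By Lemma~\ref{moves}(i) we may then
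  replace $g$ by the single function $1-w_1$. The result is the
  hypersurface $\sum_{i\geq2}u_iw_i=1-w_1$, which is an affine space.
  Thus $X_{I_K}$ is stably trivial.

  It remains to define the action. Let $F\subseteq\OO(W)$ be a
  finite-dimensional submodule generating the ideal of $Y_{I_K}$, and
  let $\sigma_1,\sigma_2\in\OO(W)^\Gamma$ lift the invariant functions
  $s^N(1-s)$ and $s^N$. With these choices,
  $$X_{I_K}=\big\{(w,a,u_1,u_2)\in W\times\AF^1\times F\times F\mid
  u_1(w)=a\sigma_1(w),\ u_2(w)=1-a\sigma_2(w)\big\}$$
  is $\Gamma$-stable, the action on $a$ being trivial. A fixed point
  would have $w=0$, where the second equation reads $0=1$. So $\Gamma$
  has no fixed point in $X_{I_K}\times\AF^j$, which is an affine space
  for some $j$.
\end{proof}

Floyd and Richardson \cite{FlRi} constructed a simplicial action without
fixed points of the alternating group $\mathfrak{A}_5$ on a triangulated
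ball. Using Proposition~\ref{free}, we fix once and for all an action of
$\mathfrak{A}_5$ without fixed points on an affine space $\AF^{m_0}$.
This defines the constant $m_0$ of Theorem~\ref{theo}.

\section{A virtual representation of $\SL_2(\FF_p)$}\label{sec-virtual}

Let $p\equiv11\pmod{1800}$ be a prime, let $H=\SL_2(\FF_p)$, and let $z$
be its central involution. The order $p(p^2-1)$ of $H$ is $120$ times a
number prime to $30$. We use two consequences of Dickson's
classification \cite[II.8.27]{Hup}. First, the simple group
$H/\langle z\rangle$ contains $\mathfrak{A}_5$. Second, every proper
subgroup of $H$ is contained in a Borel subgroup, or is contained in the
normalizer of a torus, or has order dividing $120$. Here a \emph{torus}
is the centralizer of a non-central semisimple element. It is cyclic of
order $p-1$ (split) or $p+1$ (non-split).

Let $H_0\subseteq H$ be the preimage of $\mathfrak{A}_5$, and let $B$ be
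the $H$-variety of $H_0$-equivariant maps $H\to\AF^{m_0}$. It is an
affine space of dimension $m=m_0[H:H_0]\leq m_0p^3$. The element $z$
acts trivially on it, and
$B^H=(\AF^{m_0})^{\mathfrak{A}_5}=\emptyset$. Hence every stabilizer
$H_x$ is a proper subgroup containing $z$, and $H/\langle z\rangle$ acts
faithfully.

By the list above, the elements of order prime to $30$ in a proper
subgroup $L\subset H$ form a normal subgroup $L^\flat$, whose index
divides $120$. Every $L$-module $V$ splits canonically as
$$V=V^{L^\flat}\oplus V(L)\,,$$
where $V(L)$ is the sum of the non-trivial isotypic components for
$L^\flat$. If $L_1^\flat\subseteq L^\flat$, then
$V(L_1)\subseteq V(L)$. We call a representation \emph{odd} if $z$ acts
on it as $-1$.

\begin{lemma}\label{character}
  There are odd $H$-modules $V_0$ and $V_1$, each containing every odd
  irreducible $H$-module, with the following property. For every proper
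  subgroup $L\ni z$, we have $V_0\simeq V_1\oplus E_L$ as $L$-modules,
  where $\dim E_L=60$, the group $L^\flat$ acts trivially on $E_L$, and
  every odd irreducible $L/L^\flat$-module occurs in $E_L$ at least
  twice.
\end{lemma}
\begin{proof}
  Let $\chi(\gamma)=60$ if $\gamma$ has order prime to $30$, let
  $\chi(\gamma)=-60$ if $z\gamma$ has order prime to $30$, and let
  $\chi(\gamma)=0$ otherwise. For $L$ as in the statement,
  $$\chi|_L=\frac{120}{[L:L^\flat]}\sum_\rho\rho(1)\,\rho\,,$$
  where $\rho$ runs over the odd irreducible characters of $L/L^\flat$.
  The coefficients are integers. They are at least $2$: if
  $[L:L^\flat]=120$, then $L$ contains a quaternion group, so $z$ is a
  commutator in $L$ and $\rho(1)\geq2$.

  In particular, $\chi$ restricts to a character of every nilpotent
  subgroup of $H$. By Brauer's characterization of characters
  \cite[\S11.1]{Ser77}, it is a virtual character. Since
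  $\chi(z\gamma)=-\chi(\gamma)$, it is the difference of the characters
  of two odd modules. We add the sum of all odd irreducible modules to
  both.
\end{proof}

We consider the $H$-module $\EE=\Hom(V_1,V_0)\oplus\Hom(V_0,V_1)$. For a
proper subgroup $L$, we say that $(\alpha,\beta)\in\EE$ is
\emph{$L$-invertible} if it is fixed by $L$ and restricts to a pair of
mutually inverse isomorphisms between $V_1(L)$ and $V_0(L)$. By
Lemma~\ref{character}, such elements exist for every proper $L\ni z$.

\begin{lemma}\label{gluing}
  There is an $H$-equivariant morphism $\varphi:B\to\EE$ such that
  $\varphi(x)$ is $H_x$-invertible for every $x\in B$.
\end{lemma}
\begin{proof}
  Let $U$ be a Sylow $p$-subgroup, let $P=TU$ be its normalizer, with
  $T$ a split torus, and let $\omega\notin T$ normalize $T$. Two
  distinct Sylow $p$-subgroups generate $H$. Hence the sets
  $\gamma B^U$, for $\gamma\in H/P$, are disjoint, and
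  $H_x\subseteq\gamma P\gamma^{-1}$ for $x\in\gamma B^U$. Let $\Sigma$
  be their union and $\ida$ its ideal.

  For a torus $Q$, let $\Sigma_Q$ be the reduced closed set of points
  fixed by some non-trivial element of $Q^\flat$. If $x\notin\Sigma$ and
  $H_x^\flat\neq1$, then $H_x^\flat$ is cyclic and is contained in a
  torus. This is the only torus that meets $H_x^\flat$ non-trivially.
  So the sets $\Sigma_Q$ are pairwise disjoint outside $\Sigma$, and
  the cokernel of
  $$\OO(B)\to\bigoplus_Q\OO(\Sigma_Q)$$
  is annihilated by $\ida^{e-1}$ for some $e\geq1$. Consequently, every
  element of $\bigoplus_Q\ida^e\OO(\Sigma_Q)$ comes from an element of
  $\ida$. Below, two maps \emph{agree along} a closed set if they are
  congruent modulo the $e$-th power of its ideal.

  We start by choosing a suitable $P$-invertible element $\varepsilon$.
  The weight spaces of $T$ in $V_0$ and $V_1$ give a decomposition
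  $\EE^T=\bigoplus_\lambda\EE_\lambda$ over the odd characters $\lambda$
  of $T$. The element $\omega$ acts on $\EE^T$ as an involution and maps
  $\EE_\lambda$ to $\EE_{\lambda^{-1}}$. Since $T^\flat$ has odd order,
  the characters that are non-trivial on $T^\flat$ come in pairs
  $\lambda\neq\lambda^{-1}$. Let $\Theta$ contain one character from
  each pair. For $\lambda\in\Theta$, the components
  $\varepsilon_\lambda$ and $(\omega\varepsilon)_\lambda$ are given by
  two isomorphisms $\alpha_\lambda,\alpha'_\lambda$ between the
  $\lambda$-weight spaces of $V_1$ and $V_0$, together with their
  inverses. We can arrange that
  \begin{equation}\label{det}
    \det(\alpha_\lambda^{-1}\alpha'_\lambda)=1\quad\text{for all }
    \lambda\in\Theta\,.
  \end{equation}
  Indeed, $V_1$ contains all odd irreducible $H$-modules, so as a
  $P$-module it has a one-dimensional direct summand of weight
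  $\lambda$. Rescaling this summand multiplies $\det\alpha_\lambda$ by
  an arbitrary non-zero scalar. It changes no other component of
  $\varepsilon$, and hence none of the $\alpha'_\mu$ with
  $\mu\in\Theta$.

  Next we construct a polynomial path $c:\AF^1\to\EE^T$ with
  $T$-invertible values such that
  $$c(0)=\varepsilon\quad\text{and}\quad c(1-t)=\omega\,c(t)\,.$$
  If $\lambda$ is trivial on $T^\flat$, let
  $c_\lambda(t)=(1-t)\varepsilon_\lambda+t(\omega\varepsilon)_\lambda$.
  If $\lambda\in\Theta$, then $\alpha_\lambda^{-1}\alpha'_\lambda$ is a
  product of elementary matrices by \eqref{det}. So $\alpha_\lambda$ is
  joined to $\alpha'_\lambda$ by a polynomial path of isomorphisms with
  polynomial inverse. This defines $c_\lambda$, and we let
  $c_{\lambda^{-1}}(t)=\omega\,c_\lambda(1-t)$.

  Let $\tau$ be a $T$-invariant function on $B$ that agrees with $0$
  along $B^U$ and with $1$ along $\omega B^U$. Replacing it by
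  $(\tau+1-\omega\tau)/2$, we may assume that $\omega\tau=1-\tau$. Then
  $\varphi_T=c\circ\tau$ is equivariant for the normalizer of $T$. For
  one non-split torus $T'$, with normalizer $L$, we let $\varphi_{T'}$
  be a constant map with $L$-invertible value. Translating by $H$, we
  obtain an $H$-equivariant family of maps $\varphi_Q:\Sigma_Q\to\EE$,
  one for each torus $Q$, with $Q$-invertible values.

  Finally we glue. By the Chinese remainder theorem and averaging, there
  is an equivariant morphism $\varphi_0:B\to\EE$ that agrees with
  $\gamma\varepsilon$ along $\gamma B^U$ for every $\gamma$. A
  non-central element of $T'$ lies in no Borel subgroup, and a
  non-central element of $T$ lies only in $P$ and
  $\omega P\omega^{-1}$. So $\Sigma_{T'}$ misses $\Sigma$, and
  $\Sigma_T\cap\Sigma\subseteq B^U\cup\omega B^U$. It follows that
  $\varphi_Q-\varphi_0\in\ida^e\OO(\Sigma_Q)\otimes\EE$ for every $Q$.
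  Hence some $\delta\in\ida\otimes\EE$ restricts to
  $\varphi_Q-\varphi_0$ on each $\Sigma_Q$, and by averaging we may take
  $\delta$ equivariant. Let $\varphi=\varphi_0+\delta$.

  The value $\varphi(x)$ is fixed by $H_x$. If $x\in\gamma B^U$, it
  equals $\gamma\varepsilon$, which is $H_x$-invertible. If
  $x\notin\Sigma$ and $H_x^\flat\neq1$, then $H_x^\flat\subseteq
  Q^\flat$ for some $Q$ and $\varphi(x)=\varphi_Q(x)$, which again
  suffices. If $H_x^\flat=1$, there is nothing to prove.
\end{proof}

\section{Proof of the Theorem}\label{sec-proof}

We keep the notation of Section~\ref{sec-virtual} and let $H^r$ act on
$X=B^r\simeq\AF^{rm}$. The stabilizer of $x=(x_1,\ldots,x_r)$ is
$L_x=\prod_iH_{x_i}$. Its elements of order prime to $30$ form the
normal subgroup $L_x^\flat=\prod_iH_{x_i}^\flat$, so the notation
$V(L_x)$ still makes sense. We give $V_0$ even degree and $V_1$ odd
degree, and split the $H^r$-module
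$$C=(V_0\oplus V_1)^{\otimes r}=C_0\oplus C_1$$
into its parts of even and odd degree. As a virtual module, $C_0-C_1$ is
the external tensor power $(V_0-V_1)^{\otimes r}$, of dimension $60^r$.

\begin{lemma}\label{tensor}
  There is an $H^r$-equivariant morphism $D:X\to\Hom(C_1,C_0)$ such that
  $D(x)$ maps $C_1(L_x)$ isomorphically onto $C_0(L_x)$ for every
  $x\in X$.
\end{lemma}
\begin{proof}
  Let $d_i$ and $d_i'$ be the two components of $\varphi(x_i)$, acting
  on the $i$-th factor of $C$ with the usual sign rule. They have square
  zero, and operators with different indices anticommute. Hence
  $\Delta_i=d_id_i'+d_i'd_i$ commutes with all of them. We let
  $$D=\sum_{i=1}^rd_i+\sum_{i=1}^r(1-\Delta_1)\cdots(1-\Delta_{i-1})\,
  d_i'\,.$$
  This operator exchanges $C_0$ and $C_1$, and
  $$D^2=\sum_{i=1}^r(1-\Delta_1)\cdots(1-\Delta_{i-1})\Delta_i
  =1-\prod_{i=1}^r(1-\Delta_i)\,.$$
  The space $C(L_x)$ is spanned by the pure tensors whose $i$-th factor
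  lies in $V_0(H_{x_i})\oplus V_1(H_{x_i})$ for some $i$. On such a
  tensor $\Delta_i=1$, by Lemma~\ref{gluing}. Thus $D(x)^2$ is the
  identity on $C(L_x)$.
\end{proof}

\begin{lemma}\label{injective}
  If $2^r\geq rm$, there is an $H^r$-equivariant morphism
  $X\to\Hom(C_1,C_0)$ all of whose values are injective.
\end{lemma}
\begin{proof}
  Let $\JJ$ be the vector space of equivariant morphisms
  $\psi:X\to\Hom(C_1,C_0)$ such that $\psi(y)$ vanishes on $C_1(L_y)$
  for every $y\in X$. We claim that for every $x$, with $L=L_x$, the
  evaluation map
  \begin{equation}\label{eval}
    \JJ\to\Hom_L\big(C_1^{L^\flat},C_0^{L^\flat}\big),\quad
    \psi\mapsto\psi(x)\,,
  \end{equation}
  is surjective. Let $A$ be in the target, extended by zero on $C_1(L)$.
  Choose $f\in\OO(X)$ with $f(x)=1$ that vanishes at the other points of
  the orbit of $x$, and on the fixed point set of every $\gamma\notin
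  L$. Then
  $$\psi(y)=\frac{1}{|L|}\sum_{\gamma\in H^r}f(\gamma^{-1}y)\,
  \gamma A\gamma^{-1}$$
  is equivariant and $\psi(x)=A$. If $f(\gamma^{-1}y)\neq0$, then
  $L_y\subseteq\gamma L\gamma^{-1}$, so $\gamma A\gamma^{-1}$ vanishes
  on $C_1(L_y)$. Hence $\psi\in\JJ$, which proves the claim.

  The variety $X$ is a finite union of locally closed strata
  $X_L=\{x\mid L_x=L\}$. On a stratum, the surjectivity of \eqref{eval}
  restricted to a given finite-dimensional subspace of $\JJ$ is an open
  condition on $x$. By quasi-compactness, one finite-dimensional
  subspace $\JJ_0\subseteq\JJ$ works for all $x\in X$.

  Fix a stratum $X_L$. The target of \eqref{eval} is a product of spaces
  of $\mu_0(\rho)\times\mu_1(\rho)$ matrices. Here
  $\rho=\rho_1\otimes\cdots\otimes\rho_r$ runs over the irreducible
  $L/L^\flat$-modules with all $\rho_i$ odd, and $\mu_j(\rho)$ is the
  multiplicity of $\rho$ in $C_j$. By Lemma~\ref{character},
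  $$\mu_0(\rho)-\mu_1(\rho)\geq2^r\geq\dim X\,.$$
  The non-injective matrices, if there are any, have codimension
  $\mu_0(\rho)-\mu_1(\rho)+1>\dim X$. Hence the pairs
  $(x,\psi)\in X_L\times\JJ_0$ for which $D(x)+\psi(x)$ is not injective
  on $C_1^{L^\flat}$ form a closed subset of dimension less than
  $\dim\JJ_0$.

  So for a general $\psi\in\JJ_0$, the map $D(x)+\psi(x)$ is injective
  on $C_1^{L_x^\flat}$ for every $x\in X$. On $C_1(L_x)$ it equals
  $D(x)$, which is injective there by Lemma~\ref{tensor}. As it is
  $L_x$-linear, it is injective on $C_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo}]
  Assume that $2^r\geq r\,m_0\,p^3$, so that $2^r\geq rm$. By
  Lemma~\ref{injective}, $X\times C_1$ embeds in $X\times C_0$ as an
  $H^r$-equivariant subbundle. The quotient $E$ is an equivariant vector
  bundle of rank $60^r$ on $X\simeq\AF^{rm}$. By the Quillen--Suslin
  theorem, its total space is an affine space of dimension
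  $rm+60^r\leq2\cdot60^r$.

  The kernel of the action of $H^r$ on $X$ is $\{\pm1\}^r$, and an
  element $(\epsilon_1,\ldots,\epsilon_r)$ of this kernel acts on the
  fibers of $E$ as the scalar $\epsilon_1\cdots\epsilon_r$. Hence
  $G_{p,r}$ acts faithfully on $E$. Adding variables with the trivial
  action, we embed $G_{p,r}$ in $\Aut(\AF^n)$ for every
  $n\geq2\cdot60^r$. The image lies in $\Aut^*(\AF^n)$, since $G_{p,r}$
  is perfect and the Jacobian is a character.

  A faithful representation of $G_{p,r}$ has an irreducible summand on
  which the central involution acts as $-1$. As an $H^r$-module, this
  summand is $\rho_1\otimes\cdots\otimes\rho_r$ with every $\rho_i$ odd.
  The group $U$ acts non-trivially on $\rho_i$, because its conjugates
  generate $H$. The torus $T$ permutes the non-trivial characters of $U$
  in orbits of length $(p-1)/2$. Thus $\dim\rho_i\geq(p-1)/2$, and
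  $\rdim G_{p,r}\geq\big(\frac{p-1}{2}\big)^r$.

  Let now $n$ be large. Let $r$ be the largest integer with
  $2\cdot60^r\leq n$, and let $y=\big(2^r/(rm_0)\big)^{1/3}$. By the
  prime number theorem for arithmetic progressions, there is a prime
  $p\equiv11\pmod{1800}$ with $y/2\leq p\leq y$. Then
  $G_{p,r}\subseteq\Aut^*(\AF^n)$, and
  $$\log\rdim G_{p,r}\geq\Big(\frac{\log2}{3}+o(1)\Big)r^2
  =\Big(\frac{\log2}{3(\log60)^2}+o(1)\Big)(\log n)^2\,.$$
  The last constant is $0.0137\ldots$, which exceeds $1/80$.
\end{proof}

We close with two consequences of the fact that the gap is not
polynomial.

\begin{corollary}
  Let $n$ be sufficiently large.
  \begin{enumerate}
  \item[(i)] Some finite group acts faithfully on $\AF^n$, although none
    of its faithful actions on $\AF^n$ has a fixed point or is
    birationally conjugate to a regular action on $\mathbb{P}^n$.
  \item[(ii)] Some finite group of automorphisms of the $n$-th Weyl
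    algebra is not isomorphic to a subgroup of
    $\operatorname{Sp}_{2n}(\KK)$.
  \end{enumerate}
\end{corollary}
\begin{proof}
  By Theorem~\ref{theo}, there is a finite group $G\subseteq\Aut(\AF^n)$
  with $\rdim G>(n+1)^2$. It embeds in none of the groups $\GL_n$,
  $\PGL_{n+1}$ and $\operatorname{Sp}_{2n}$. This gives (i). It also
  gives (ii), since $G$ acts faithfully on the algebra of differential
  operators on $\AF^n$.
\end{proof}

\end{document}
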